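\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,booktabs,tabularx}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{cproof}{\begin{proof}[Proof of the claim]}{\end{proof}}

\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\IP}{\textsc{Interval Placement}}
\DeclareMathOperator{\rk}{cr}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\inn}{in}
\DeclareMathOperator{\out}{out}

\title{Computing the cycle rank of arbitrary digraphs\\ in fixed-parameter time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
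\maketitle

\begin{abstract}
The \emph{cycle rank} of a digraph is the least number of rounds needed to make it acyclic, if each round deletes one vertex from every nontrivial strong component.
Introduced by Eggan in 1963, it is the directed counterpart of treedepth and an upper bound on directed pathwidth.
Giannopoulou, Hunter, and Thilikos~[DAM~2012] and Gruber~[DMTCS~2012] asked whether computing it is fixed-parameter tractable.
Kim, Kwon, and Lee~[2026] recently proved this for semicomplete digraphs.
In that class small cycle rank implies small directed cliquewidth, but Gomes, Lopes, and Mnich~[2026] showed that this implication fails once every vertex may have one non-neighbor.

We answer the question for all digraphs.
We give a deterministic algorithm that decides whether an $n$-vertex digraph has cycle rank at most~$k$ in time $2^{2^{\Ocal(k)}}\cdot n^{\Ocal(1)}$, and that outputs a witnessing elimination forest if it does.
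More generally, deciding whether the deletion of at most $p$ vertices brings the cycle rank down to at most~$k$ is fixed-parameter tractable parameterized by $k+p$.
The proof rests on a structural theorem: for any two elimination forests of height at most~$d$, one can delete at most $4^{d+1}$ vertices, including any prescribed one, so that both forests fall apart into subtrees with the same vertex sets.
This turns the improvement of an elimination forest into a cut problem, which we solve by flow-augmentation.
As an application, the star height of a bideterministic regular language can be computed in fixed-parameter time.
\end{abstract}

\noindent\textbf{Keywords.} Cycle rank, parameterized complexity, digraph width measures, flow-augmentation, star height

\section{Introduction}\label{sec:intro}

The basic width parameters of undirected graphs can be computed exactly whenever they are small.
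Treewidth and pathwidth are fixed-parameter tractable~\cite{Bodlaender96,BK96}, and so is treedepth~\cite{Rankings}, for which Reidl, Rossmanith, S\'anchez Villaamil, and Sikdar~\cite{RRSS} obtained the run time $2^{\Ocal(k^2)}\cdot n$.
The usual plan is to find a decomposition that is somewhat too wide and then improve it by dynamic programming.
It succeeds because each part of the decomposition is attached to the rest of the graph through few vertices.

For digraphs, this property is lost.
Measures such as directed treewidth~\cite{JRST} and directed pathwidth vanish on acyclic digraphs, so the parts of a decomposition may be joined by arbitrarily complicated acyclic patterns.
Directed treewidth can be approximated in fixed-parameter time~\cite{CLMS}, and directed pathwidth can be computed in polynomial time for every fixed width~\cite{Tamaki}.
Exact fixed-parameter algorithms, however, have been developed mainly for dense digraphs.
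Call a digraph \emph{$h$-semicomplete} if no vertex has more than $h$ non-neighbors, and \emph{semicomplete} if this holds with $h=0$.
Fomin and Pilipczuk~\cite{FP} compute the directed pathwidth of semicomplete digraphs in fixed-parameter time, and Kitsunai, Kobayashi, and Tamaki~\cite{KKT} do the same for $h$-semicomplete digraphs.
Gomes, Lopes, and Mnich~\cite{GLM} recently carried the approximation algorithm, the obstructions, and the routing applications of this theory over to $h$-semicomplete digraphs.
Their work is driven by the question of how far beyond semicomplete digraphs such results reach.

We take up this question for the oldest of these measures.
The \emph{cycle rank} $\rk(D)$ of a digraph~$D$ (Definition~\ref{def:cr}) was introduced by Eggan~\cite{Eggan} to study the star height of regular languages.
It is at least the directed pathwidth~\cite{Gruber}, and on digraphs in which every arc has a reverse it is the treedepth minus one.
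It also measures the least height of an elimination tree for the $LU$ factorization of a sparse unsymmetric matrix~\cite{EL,KU}.
Gruber~\cite{Gruber} proved that computing it is \textsf{NP}-hard and gave an $\Ocal(\log^{3/2}n)$-approximation.
Giannopoulou, Hunter, and Thilikos~\cite{GHT} observed that $\rk(D)\le k$ can be tested in time $n^{\Ocal(k)}$.
Both papers, from 2012, raise the question of whether the problem is fixed-parameter tractable parameterized by~$k$.
Hatzel, Kwon, Lee, and Wiederrecht~\cite{HKLW}, who determined the unavoidable butterfly minors of digraphs of large cycle rank, restated the question in 2025 and pointed out that even a fixed-parameter approximation was missing.

The closest earlier result is due to Kim, Kwon, and Lee~\cite{KKL}, who gave a fixed-parameter algorithm for the cycle rank of semicomplete digraphs.
That class has a special feature: small directed pathwidth, and hence small cycle rank, implies small directed cliquewidth~\cite[Lemma~2.14]{FP}, which makes dynamic programming available again.
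This feature is fragile.
Gomes, Lopes, and Mnich~\cite{GLM} construct acyclic $1$-semicomplete digraphs of arbitrarily large directed cliquewidth, and these digraphs have cycle rank zero.

\subparagraph*{Our contributions.}
Our first result answers the question of~\cite{GHT,Gruber} with no assumption on the digraph.
The witness that it outputs is an \emph{elimination forest} (Definition~\ref{def:forest}), which records the vertex deleted from each strong component in each round.

\begin{theorem}\label{thm:main}
Let $D$ be a digraph on $n$ vertices and $k$ be a non-negative integer.
There is a deterministic algorithm with run time $2^{2^{\Ocal(k)}}\cdot n^{\Ocal(1)}$ that outputs an elimination forest of~$D$ of height at most~$k$ or correctly reports that $\rk(D)>k$.
\end{theorem}

Our second result allows an initial deletion of vertices.
For $p=0$ it gives Theorem~\ref{thm:main}.
For $k=0$ the problem is \textsc{Directed Feedback Vertex Set}, which Chen, Liu, Lu, O'Sullivan, and Razgon~\cite{CLLOR} showed to be fixed-parameter tractable, with a much better run time than ours.

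\begin{theorem}[Simplified]\label{thm:deletion-simple}
Given a digraph $D$ on $n$ vertices and non-negative integers $k$ and~$p$, one can decide in time $2^{2^{\Ocal(k+p)}}\cdot n^{\Ocal(1)}$ whether $\rk(D\setminus X)\le k$ for some set $X$ of at most $p$ vertices.
\end{theorem}

Our third result is the structural fact that replaces dynamic programming.
A set is \emph{closed} in a rooted forest if it contains all ancestors of its elements.

\begin{theorem}[Simplified]\label{thm:closure-simple}
Given two elimination forests of height at most $d$ of the same digraph, every vertex lies in a set of at most $4^{d+1}$ vertices that is closed in both.
\end{theorem}

The bound cannot be lowered below $2^d-1$ (Observation~\ref{obs:tight}).
Finally, we return to Eggan's motivation.
Computing the star height is \textsf{NP}-hard already for bideterministic languages~\cite{Gruber}, which are defined in Section~\ref{sec:star}.

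\begin{corollary}\label{cor:star}
Given a deterministic automaton of size $n$ for a bideterministic language, one can decide in time $2^{2^{\Ocal(k)}}\cdot n^{\Ocal(1)}$ whether the language has star height at most~$k$.
\end{corollary}

Apart from textbook facts, the proofs of our three theorems use a single external result, the directed flow-augmentation theorem of Kim, Kratsch, Pilipczuk, and Wahlstr\"om~\cite{KKPW} (Proposition~\ref{prop:flow}).

\subparagraph*{Further research.}
We leave two questions.
The first is whether the dependence on $k$ can be reduced to $2^{k^{\Ocal(1)}}$, as for treedepth.
By Observation~\ref{obs:tight}, this would need more than a better bound in Theorem~\ref{thm:closure-simple}.
The second is whether measures such as DAG-width and Kelly-width admit an analogue of Theorem~\ref{thm:closure-simple} that is strong enough to give an algorithm.

\subparagraph*{Organization.}
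Section~\ref{sec:overview} outlines the proof, and Section~\ref{sec:prelim} contains the definitions and the statement of flow-augmentation.
Section~\ref{sec:closure} proves the full version of Theorem~\ref{thm:closure-simple}.
Section~\ref{sec:placement} solves an auxiliary labeling problem.
Section~\ref{sec:algorithm} combines the two to prove Theorems~\ref{thm:main} and~\ref{thm:deletion-simple} and Corollary~\ref{cor:star}.

\section{Overview of our techniques}\label{sec:overview}

We describe the case $p=0$.
By iterative compression~\cite{RSV}, we may assume that we have an elimination forest $F$ of height $d\le k+1$.
For a vertex $v$, let $F_v$ be the set of its descendants and $\rho(v)=\rk(D[F_v])$.
We compute the numbers $\rho(v)$ from the leaves upwards.
So assume that $F$ is a tree with root $r$, that $\rho(v)$ is known for all $v\ne r$, and that we are looking for an elimination forest $T$ of height at most~$k$.
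A dynamic program would store, for each subtree of $F$, how partial solutions interact with the rest of the digraph.
No small summary of this kind is apparent, since sibling subtrees can be joined by any acyclic pattern of arcs.
We store only the number $\rho(v)$, and we deal with all arcs at once in a global cut problem.

\subparagraph*{Two elimination forests.}
Start from $r$, add its ancestors in $T$, then the ancestors in $F$ of the added vertices, then their ancestors in $T$, and so on.
The key point is that this process stays small.
Every subtree of one forest is strongly connected, so it has a highest vertex in the other forest.
It follows that, along a suitably chosen sequence of ancestor steps, the depths in each of the two forests strictly increase.
Hence the process ends with a set $S$ of at most $4^{d+1}$ vertices (Theorem~\ref{thm:closure}).
Every strong component of $D\setminus S$ is then the vertex set of a subtree of both $F$ and~$T$.
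In other words, $T$ rearranges only the vertices of~$S$, and what hangs below them are subtrees of $F$ whose cycle ranks we know.

\subparagraph*{From forests to intervals.}
We can afford to guess the shape of $T$ on $S$, but not the vertices of~$S$.
Order the children of every vertex of $T$ topologically.
The vertices of $S$ then become nested intervals, which we call \emph{slots}, on a line with $2|S|+1$ points.
Every other vertex gets a point of the line as its \emph{label}, and no arc goes from an interval or point to one that lies entirely to its left.
Each point has a \emph{budget}, the height still available for subtrees placed there.

It remains to require that every strong component of $D\setminus S$ has cycle rank within its budget.
This depends on the unknown set $S$, but we can replace it by a condition on single vertices: a vertex $v$ may receive only labels whose budget is at least $\rho(v)$.
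This condition is sufficient for every choice of $S$, as each strong component lies inside $F_v$ for one of its own vertices~$v$.
It is satisfied by the set $S$ above, as that set is closed in~$F$.
We thus obtain a list labeling problem, \IP{}, with $2^{\Ocal(d)}$ labels and slots.

\subparagraph*{Filling the slots.}
We describe the label of a vertex by threshold statements of the form ``the label is at least $i$''.
Such encodings have been used for other deletion problems over ordered domains~\cite{CEM,OPW}.
The constraints become arcs of a network, and putting a vertex into a slot corresponds to deleting a \emph{bundle} of arcs.
We need an $st$-cut that uses at most one bundle per slot.
Flow-augmentation turns this cut into a minimum cut, so that it takes one arc from each path of a maximum flow.
We then follow the treatment of bundles with pairwise linked arcs by Kim et al.~\cite{KKPW}.
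After discarding impossible candidates, the flow paths that serve the same slot visit the candidates in the same order, and a greedy sweep finds a solution.
Since we have a separate budget for each slot, we give this argument in full.

\section{Definitions and preliminaries}\label{sec:prelim}

This section introduces cycle rank through elimination forests and rankings, and states the flow-augmentation theorem.

\subparagraph*{Digraphs.}
Unless stated otherwise, digraphs are finite and have no loops or parallel arcs; opposite arcs are allowed.
We write $D[X]$ for the subdigraph induced by $X$ and $D\setminus X$ for $D[V(D)\setminus X]$.
A set $Z\subseteq V(D)$ is \emph{strong} if it is non-empty and $D[Z]$ is strongly connected, so single vertices are strong.
The \emph{strong components} are the maximal strong sets.
In a \emph{topological order} of them, every arc between two components goes from the earlier one to the later one.
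For integers $a$ and $b$, we write $[a,b]$ for the set of integers $i$ with $a\le i\le b$, and $[b]$ for $[1,b]$.

\begin{definition}[Cycle rank \cite{Eggan}]\label{def:cr}
If $D$ is acyclic, then $\rk(D)=0$.
If $D$ is strongly connected and has a cycle, then $\rk(D)=1+\min_{v\in V(D)}\rk(D\setminus\{v\})$.
Otherwise, $\rk(D)$ is the maximum of $\rk(D[C])$ over the strong components $C$ of~$D$.
\end{definition}

\subparagraph*{Elimination forests and rankings.}
In a rooted forest $F$, every vertex counts as its own ancestor and descendant, and $F_v$ is the set of descendants of~$v$.
Roots have \emph{depth} zero, and the \emph{height} of $F$ is the largest depth.
A set is \emph{$F$-closed} if it contains all ancestors of its elements.

\begin{definition}[Elimination forest]\label{def:forest}
An \emph{elimination forest} of $D$ is a rooted forest $F$ on $V(D)$ such that
\begin{enumerate}[label=(\roman*)]
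\item the sets $F_u$, for the roots $u$, are the strong components of $D$, and
\item for every vertex $v$, the sets $F_u$, for the children $u$ of $v$, are the strong components of $D[F_v\setminus\{v\}]$.
\end{enumerate}
\end{definition}

Every set $F_v$ is strong, and $F$ restricted to it is an elimination forest of $D[F_v]$.
By induction on Definition~\ref{def:cr}, the cycle rank of a non-empty digraph is the least height of an elimination forest; see also~\cite{Gruber,HKLW}.

\begin{observation}\label{obs:top}
Let $F$ be an elimination forest of $D$.
\begin{enumerate}[label=(\roman*)]
\item Every strong set $Z$ contains a vertex, denoted by $\tp_F(Z)$, that is an ancestor of all vertices of~$Z$.
\item If $S$ is $F$-closed and $C$ is a strong component of $D\setminus S$, then $C=F_v$ for $v=\tp_F(C)$.
\end{enumerate}
\end{observation}

\begin{proof}
The set $Z$ lies in a strong component of $D$, so there is a deepest vertex $v$ with $Z\subseteq F_v$.
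If $v\notin Z$, then $Z$ lies in a strong component of $D[F_v\setminus\{v\}]$, which contradicts the choice of~$v$.
This proves~(i).
In~(ii), we have $v\notin S$, so $F_v$ avoids the $F$-closed set~$S$.
As $F_v$ is strong and contains $C$, it equals~$C$.
\end{proof}

\begin{definition}[Rankings]
A \emph{ranking} of $D$ is a map $c$ from $V(D)$ to the non-negative integers such that every strong set has a unique vertex of largest value.
It is a \emph{$(k,p)$-ranking} if all its values are at most $k+p$ and at most $p$ vertices have a value greater than~$k$.
It is \emph{optimal} if its largest value is as small as possible.
\end{definition}

The restriction of a $(k,p)$-ranking to an induced subdigraph is again a $(k,p)$-ranking.
Also, a ranking of $D\setminus\{v\}$ extends to $D$ by giving $v$ a value larger than all others.

\begin{observation}\label{obs:ranking}
Let $D$ be a digraph.
\begin{enumerate}[label=(\roman*)]
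\item Given a ranking $c$ of $D$ with values at most $d$, we can compute in polynomial time an elimination forest of height at most $d$ in which $c$ strictly decreases from parents to children.
\item $D$ has a ranking with values at most $k$ if and only if $\rk(D)\le k$.
\item $D$ has a $(k,p)$-ranking if and only if $\rk(D\setminus X)\le k$ for some set $X$ with $|X|\le p$.
\end{enumerate}
\end{observation}

\begin{proof}
For (i), make the vertex of largest value of each strong component a root, and recurse on the rest of the component.
This also gives one direction of~(ii).
For the other, take an elimination forest of height at most $k$ and give each vertex the value $k$ minus its depth.
This is a ranking by Observation~\ref{obs:top}(i).
For (iii), given a $(k,p)$-ranking, let $X$ consist of the vertices of value greater than~$k$.
Conversely, extend a ranking of $D\setminus X$ with values at most $k$ by giving the vertices of $X$ the values $k+1,\dots,k+|X|$.
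\end{proof}

\subparagraph*{Cuts.}
Let $G$ be a digraph with two vertices $s$ and $t$.
An \emph{$st$-cut} is a set of arcs that meets every path from $s$ to~$t$.
It is \emph{minimal} if no proper subset is an $st$-cut, and \emph{minimum} if no $st$-cut is smaller.
For a set $A$ of ordered pairs of vertices, $G+A$ is obtained by adding these pairs as new arcs of infinite capacity.
When only cuts of size at most $z$ matter, each new arc can be replaced by $z+1$ parallel copies, and we do so.

\begin{proposition}[Deterministic flow-augmentation, Kim, Kratsch, Pilipczuk, and Wahlstr\"om~\cite{KKPW}]\label{prop:flow}
There is an algorithm that, given a digraph $G$ on $N$ vertices, $s,t\in V(G)$, and a positive integer $z$, outputs in time $2^{\Ocal(z^4\log z)}\cdot N^{\Ocal(1)}$ a family $\mathcal A$ of subsets of $V(G)\times V(G)$ with the following property.
For every minimal $st$-cut $Z$ of $G$ with $|Z|\le z$, there is $A\in\mathcal A$ such that $Z$ is a minimum $st$-cut of $G+A$.
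\end{proposition}

\subparagraph*{Parameterized complexity.}
A problem with input size $n$ and parameter $k$ is \emph{fixed-parameter tractable} if it can be solved in time $f(k)\cdot n^{\Ocal(1)}$ for a computable function~$f$.
For further background, see~\cite{Cygan}.
In all our run times, the degree of the polynomial in $n$ is an absolute constant.

\section{Closed sets of two elimination forests}\label{sec:closure}

In this section, we compare two elimination forests of the same digraph.
We then show that the bound we obtain is optimal up to the base of the exponential.

\begin{theorem}\label{thm:closure}
Let $F$ and $T$ be elimination forests of a digraph $D$, both of height at most $d$, and let $W\subseteq V(D)$.
There is a set $S\supseteq W$ with $|S|\le 4^{d+1}\cdot|W|$ that is both $F$-closed and $T$-closed.
Moreover, every strong component of $D\setminus S$ equals $F_u$ for some vertex $u$ and $T_{u'}$ for some vertex~$u'$.
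\end{theorem}

\begin{proof}
The last statement follows from Observation~\ref{obs:top}(ii).
A union of closed sets is closed, so it suffices to consider $W=\{v\}$.

Let $\Phi_i=F$ for odd $i$ and $\Phi_i=T$ for even~$i$.
A \emph{trail} to a vertex $w$ is a sequence $(v_0,\dots,v_q)$ with $v_0=v$ and $v_q=w$ such that $v_i$ is an ancestor of $v_{i-1}$ in $\Phi_i$ for every $i\in[q]$.
Let $S$ be the set of vertices to which there is a trail.
Then $v\in S$.
Since a trail can be extended by repeating its last vertex, it can be continued with an ancestor in either forest.
Thus $S$ is $F$-closed and $T$-closed.

For a trail and $i\in[q]$, let $\delta_i$ be the depth of $v_i$ in $\Phi_i$.
For every $w\in S$, fix a trail to $w$ with $q$ minimum and, subject to this, with $\delta_1+\dots+\delta_q$ minimum.

\begin{claim}\label{clm:increase}
Each fixed trail satisfies $\delta_i<\delta_{i+2}$ for all $i\in[q-2]$.
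\end{claim}

\begin{cproof}
Let $Z$ be the set of descendants of $v_{i+1}$ in $\Phi_{i+1}$.
It is strong and contains $v_i$ and $v_{i+1}$.
Let $y=\tp_{\Phi_i}(Z)$.
In $\Phi_i$, the vertex $y$ is an ancestor of $v_i$, and hence of $v_{i-1}$.
In $\Phi_{i+1}$, the vertex $v_{i+1}$ is an ancestor of $y$, because $y\in Z$.
So replacing $v_i$ by $y$ gives a trail to $w$ of the same length.
If $y\ne v_i$, this decreases $\delta_i$ and changes no other depth, which is impossible.
Therefore $y=v_i$, and $v_i$ is an ancestor of $v_{i+1}$ in $\Phi_i$.

Since $\Phi_{i+2}=\Phi_i$, the vertex $v_{i+2}$ is also an ancestor of $v_{i+1}$ in $\Phi_i$.
Assume that $\delta_{i+2}\le\delta_i$.
Then $v_{i+2}$ is an ancestor of $v_i$, and hence of $v_{i-1}$, in $\Phi_i$.
Removing $v_i$ and $v_{i+1}$ leaves a shorter trail to $w$, a contradiction.
\end{cproof}

Associate with $w$ the two subsets $\{\delta_i\mid i\text{ odd}\}$ and $\{\delta_i\mid i\text{ even}\}$ of $[0,d]$ given by its fixed trail.
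By Claim~\ref{clm:increase}, these subsets determine $q$ and the sequence $(\delta_1,\dots,\delta_q)$.
This sequence determines the trail, since $v_i$ is the only ancestor of $v_{i-1}$ of depth $\delta_i$ in $\Phi_i$.
Distinct vertices of $S$ thus have distinct pairs of subsets, so $|S|\le 2^{d+1}\cdot2^{d+1}$.
\end{proof}

\begin{observation}\label{obs:tight}
For every $d\ge1$, some digraph on $2^d-1$ vertices has two elimination forests of height at most $d$ in which the only non-empty set closed in both is the whole vertex set.
\end{observation}

\begin{proof}
Take the vertex set $[2^d-1]$, with arcs in both directions between consecutive integers.
The strong sets are the non-empty intervals.
Let $\nu(i)$ be the exponent of the largest power of two dividing~$i$.
Every non-empty interval of positive integers has a unique element maximizing~$\nu$, so $i\mapsto\nu(i)$ and $i\mapsto\nu(i+1)$ are rankings with values at most~$d$.
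Let $F$ and $T$ be their forests from Observation~\ref{obs:ranking}(i).
Two consecutive integers form a strong set, so in each forest the one of larger value is an ancestor of the other.
Hence the neighbors of an odd vertex are among its ancestors in $F$, and the neighbors of an even vertex are among its ancestors in~$T$.
A set closed in both forests therefore contains all neighbors of its elements.
\end{proof}

\section{A fixed-parameter algorithm for Interval Placement}\label{sec:placement}

In this section, we solve the following problem, which does not mention cycle rank.

\medskip\noindent
\begin{tabularx}{\textwidth}{@{}lX@{}}
\toprule
\multicolumn{2}{@{}l}{\IP}\\
\midrule
\textbf{Input:} & A digraph $D$, positive integers $L$ and $m$, a list $\Lambda(v)\subseteq[L]$ for every $v\in V(D)$, and a non-empty interval $J_\sigma=[a_\sigma,b_\sigma]\subseteq[L]$ for every $\sigma\in[m]$.\\
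\textbf{Goal:} & Find a placement or report that there is none.\\
\bottomrule
\end{tabularx}
\medskip

\noindent We call the elements of $[L]$ \emph{labels} and the elements of $[m]$ \emph{slots}.
A \emph{placement} gives every vertex $v$ either a label $\lambda\in\Lambda(v)$, and then we set $I(v)=\{\lambda\}$, or a slot $\sigma$, and then we set $I(v)=J_\sigma$.
No slot may be given to two vertices, and we require that
\begin{equation}\label{eq:arc}
\min I(u)\le\max I(v)\qquad\text{for every arc }(u,v)\text{ of }D.
\end{equation}

\begin{theorem}\label{thm:placement}
\IP{} on a digraph with $n$ vertices can be solved in time $2^{(m+L)^{\Ocal(1)}}\cdot n^{\Ocal(1)}$.
\end{theorem}

\subsection{From placements to cuts}

We build a digraph $G$, whose vertices we call \emph{nodes}.
The nodes are $s$, $t$, and $v_i^-$ and $v_i^+$ for all $v\in V(D)$ and $i\in[L+1]$.
The node $v_i^-$ stands for the statement $\max I(v)\ge i$, and $v_i^+$ for the statement $\min I(v)\ge i$.
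The arcs of $G$ are:
\begin{enumerate}[label=(G\arabic*)]
\item $(s,v_1^-)$ and $(v_{L+1}^+,t)$, for every $v\in V(D)$;
\item $(v_{i+1}^-,v_i^-)$, for every $v\in V(D)$ and $i\in[L]$;
\item $(u_i^+,v_i^-)$, for every arc $(u,v)$ of $D$ and $i\in[L+1]$;
\item $e(v,i,j)=(v_i^-,v_j^+)$, for every $v\in V(D)$ and all $i,j\in[L+1]$ such that no $\lambda\in\Lambda(v)$ satisfies $i\le\lambda<j$.
\end{enumerate}
For a vertex $x$ and a slot $\sigma$, the \emph{bundle} $B(x,\sigma)$ is the set of arcs $e(x,i,j)$ of $G$ with $i\le b_\sigma$ and $j>a_\sigma$.
A \emph{selection} is a partial map $\sigma\mapsto x_\sigma$ from the slots to $V(D)$, not necessarily injective.
It is \emph{good} if the union of its bundles $B(x_\sigma,\sigma)$ is an $st$-cut of~$G$.

\begin{lemma}\label{lem:cuts}
If there is a placement, then there is a good selection.
From a good selection, a placement can be computed in polynomial time.
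\end{lemma}

\begin{proof}
Given a placement, let $x_\sigma$ be the vertex with slot $\sigma$, if there is one, and let
\[
R=\{s\}\cup\{v_i^-\mid i\le\max I(v)\}\cup\{v_j^+\mid j\le\min I(v)\}.
\]
Then $t\notin R$.
No arc of type (G1) or (G2) leaves $R$, and by~\eqref{eq:arc} no arc of type (G3) does.
If $e(v,i,j)$ leaves $R$, then $i\le\max I(v)$ and $j>\min I(v)$.
By (G4), $I(v)$ cannot be a single label from $\Lambda(v)$.
So $v$ has a slot $\sigma$, and $e(v,i,j)\in B(x_\sigma,\sigma)$.
Hence the selection is good.

Conversely, take a good selection, and let $R$ be the set of nodes reachable from $s$ after deleting its bundles from~$G$.
For $v\in V(D)$, let
\[
\inn(v)=\max\{i\mid v_i^-\in R\}\qquad\text{and}\qquad\out(v)=\max\{j\mid v_j^+\in R\}.
\]
Both are defined, because $(s,v_1^-)$ and $e(v,1,1)$ are arcs of $G$ that lie in no bundle.
As $t\notin R$, we have $\out(v)\le L$.
By (G3), $\out(u)\le\inn(v)$ for every arc $(u,v)$ of~$D$.
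To obtain~\eqref{eq:arc}, it is therefore enough to choose $I(v)$ with
\[
\min I(v)\le\out(v)\qquad\text{and}\qquad\max I(v)\ge\inn(v).
\]
If some $\lambda\in\Lambda(v)$ satisfies $\inn(v)\le\lambda\le\out(v)$, we give $v$ this label.
Otherwise, $e(v,\inn(v),\out(v)+1)$ is an arc of $G$, and it leaves~$R$.
It then lies in a bundle $B(v,\sigma)$ with $x_\sigma=v$, so $\inn(v)\le b_\sigma$ and $\out(v)\ge a_\sigma$, and we give $v$ the slot~$\sigma$.
A slot $\sigma$ is given to no vertex other than $x_\sigma$, so this is a placement.
\end{proof}

\subsection{Finding a good selection}

\begin{lemma}\label{lem:selection}
Let $z=m(L+1)^2$.
In time $2^{z^{\Ocal(1)}}\cdot n^{\Ocal(1)}$, we can find a good selection or correctly report that there is none.
\end{lemma}

\begin{proof}
If $G$ has no path from $s$ to $t$, the empty selection is good.
Otherwise, the algorithm explores the branches described below.
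It outputs only selections that it has verified to be good, and it reports that there is none if all branches are abandoned.
So we must show that some branch succeeds whenever a good selection exists.
For the analysis, fix a good selection $\sigma\mapsto x_\sigma$ and a minimal $st$-cut $Z$ contained in the union of its bundles.
Then $|Z|\le z$, and all arcs of $Z$ have type~(G4).

First, we branch over the sets $A\in\mathcal A$ given by Proposition~\ref{prop:flow} for $G$ and~$z$.
We compute a largest family $P_1,\dots,P_q$ of arc-disjoint paths from $s$ to $t$ in $G+A$, and we abandon the branch if $q>z$.
Consider a set $A$ for which $Z$ is a minimum $st$-cut of $G+A$.
By Menger's theorem, $q=|Z|$, every path $P_h$ contains exactly one arc of $Z$, and every arc of $Z$ lies on one of these paths.
Let $R$ be the set of nodes reachable from $s$ in $G+A$ without using~$Z$.
Then the following holds.
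\begin{quote}
$(\ast)$ On each path $P_h$, the nodes up to the tail of its arc in $Z$ belong to $R$, and the nodes from the head of this arc onwards do not.
\end{quote}
Indeed, the former are reached along $P_h$, and the latter reach $t$ along $P_h$ without using~$Z$.

Second, we branch over all ways of choosing, for each $h\in[q]$, a slot $\sigma_h$ and numbers $i_h,j_h\in[L+1]$ with $i_h\le b_{\sigma_h}$ and $j_h>a_{\sigma_h}$.
There are at most $z^z$ choices.
We write $e_h(y)=e(y,i_h,j_h)$.
We call a branch \emph{correct} if $A$ is as above and, for every $h$, the arc of $Z$ on $P_h$ is $e_h(x_{\sigma_h})$.
A correct branch exists, since $Z$ is contained in the union of the bundles.

For a slot $\sigma$, let $H_\sigma=\{h\in[q]\mid\sigma_h=\sigma\}$.
From now on, we ignore the slots with $H_\sigma=\emptyset$.
Let $Y_\sigma$ be the set of vertices $y$ such that $e_h(y)$ is an arc of $P_h$ for every $h\in H_\sigma$.
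In a correct branch, $x_\sigma\in Y_\sigma$.
Each $h\in H_\sigma$ defines a linear order on $Y_\sigma$, in which $y<_h y'$ if $e_h(y)$ comes before $e_h(y')$ on~$P_h$.
We apply the following rule for as long as possible.
\begin{quote}
\emph{If $h,g\in H_\sigma$ and $y,y'\in Y_\sigma$ satisfy $i_h\ge i_g$, $y<_h y'$, and $y'<_g y$, then remove $y'$ from~$Y_\sigma$.}
\end{quote}

\begin{claim}\label{clm:filter}
In a correct branch, the rule never removes $x_\sigma$ from $Y_\sigma$.
\end{claim}

\begin{cproof}
Assume that $y'=x_\sigma$.
Since $y<_h y'$, the tail $y_{i_h}^-$ of $e_h(y)$ belongs to $R$ by~$(\ast)$.
As $i_h\ge i_g$ and $Z$ has no arc of type (G2), also $y_{i_g}^-\in R$.
But this node is the tail of $e_g(y)$, which comes after $e_g(x_\sigma)$ on $P_g$.
This contradicts~$(\ast)$.
\end{cproof}

We abandon the branch if some set $Y_\sigma$ is now empty.
Otherwise, the orders $<_h$ with $h\in H_\sigma$ coincide on $Y_\sigma$.
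Indeed, if two of them disagreed on a pair, we could name them so that $i_h\ge i_g$, and then name the pair so that the rule applies.
We denote the common order by~$<$.

Finally, we sweep through these orders.
We maintain a vertex $y_\sigma\in Y_\sigma$ for each slot, initially the least one.
Let $Z'=\{e_h(y_{\sigma_h})\mid h\in[q]\}$.
We call an arc \emph{pending} if it is $e_h(y)$ for some $h\in[q]$ and $y\in Y_{\sigma_h}$ with $y>y_{\sigma_h}$.
If $Z'$ is an $st$-cut of $G$, we output the selection $\sigma\mapsto y_\sigma$, which is good because its bundles contain~$Z'$.
Otherwise, we find a path $Q$ from $s$ to $t$ in $G$ that avoids~$Z'$.
If $Q$ has no pending arc, we abandon the branch.
If it has one, let $e_h(y)$ be the first.
We set $y_{\sigma_h}:=y$, update $Z'$, and repeat.

\begin{claim}\label{clm:sweep}
In a correct branch, $y_\sigma\le x_\sigma$ holds for all slots throughout the sweep, and the branch is not abandoned.
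\end{claim}

\begin{cproof}
By Claim~\ref{clm:filter}, $x_\sigma\in Y_\sigma$, so the inequalities hold initially.
While they hold, every arc of $Z$ is in $Z'$ or is pending.
The path $Q$ meets $Z$ and avoids $Z'$, so it has a pending arc.
Moreover, $Q$ uses no arc of $Z$ before its first pending arc $e_h(y)$, so the tail of $e_h(y)$ belongs to~$R$.
By~$(\ast)$, the arc $e_h(y)$ does not come after $e_h(x_{\sigma_h})$ on~$P_h$.
This means that $y\le x_{\sigma_h}$, so the update preserves the inequalities.
\end{cproof}

Every update strictly increases some $y_\sigma$, so the sweep stops after at most $mn$ updates.
By Claim~\ref{clm:sweep}, a correct branch outputs a good selection.
For the run time, $G$ has $2n(L+1)+2$ nodes, there are at most $|\mathcal A|\cdot z^z$ branches, and each takes time polynomial in $n+z$.
The bound now follows from Proposition~\ref{prop:flow}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:placement}]
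Build $G$ and apply Lemma~\ref{lem:selection}.
By Lemma~\ref{lem:cuts}, a good selection yields a placement, and if there is no good selection, then there is no placement.
\end{proof}

\section{Computing the cycle rank}\label{sec:algorithm}

In this section, we reduce the search for a $(k,p)$-ranking to \IP{}, and then derive our algorithmic results.

\subsection{Templates}\label{sec:templates}

A template describes the upper part of an elimination forest without naming its vertices.

\begin{definition}[Templates]
A \emph{$(k,p)$-template} with $L$ labels and $m$ slots consists of a \emph{budget} $\beta(\lambda)\in[-1,k]$ for every $\lambda\in[L]$, and a non-empty interval $J_\sigma\subseteq[L]$ and a \emph{rank} $c_\sigma\in[0,k+p]$ for every $\sigma\in[m]$, such that:
\begin{enumerate}[label=(T\arabic*)]
\item if $\sigma\ne\tau$, $J_\sigma\cap J_\tau\ne\emptyset$, and $c_\sigma\ge c_\tau$, then $c_\sigma>c_\tau$ and $J_\tau\subseteq J_\sigma$;
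\item if $\lambda\in J_\sigma$, then $\beta(\lambda)<c_\sigma$;
\item at most $p$ slots have rank greater than $k$.
\end{enumerate}
\end{definition}

Throughout this subsection, $D$ is a digraph, $F$ is an elimination forest of $D$ of height at most $d$, and $r$ is a root of~$F$.
For $v\ne r$, let $\rho(v)=\rk(D[F_v])$.
The \emph{instance of a template} is the instance of \IP{} on $D$ with the labels and slots of the template and the lists
\[
\Lambda(r)=\emptyset,\qquad\Lambda(v)=\{\lambda\in[L]\mid\rho(v)\le\beta(\lambda)\}\quad\text{for }v\ne r.
\]
We first show that every placement yields a ranking.

\begin{lemma}\label{lem:sound}
Given a placement for the instance of a $(k,p)$-template, and an optimal ranking of $D[F_v]$ for every $v\ne r$, we can compute a $(k,p)$-ranking of $D$ in polynomial time.
\end{lemma}

\begin{proof}
Let $S$ be the set of vertices that have a slot.
For $x\in S$ with slot $\sigma$, set $c(x)=c_\sigma$.
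Let $C$ be a strong component of $D\setminus S$.
By~\eqref{eq:arc}, labels do not decrease along the arcs of $D[C]$, so all vertices of $C$ have the same label~$\lambda$.
Let $v=\tp_F(C)$.
Then $\lambda\in\Lambda(v)$, so $v\ne r$ and $\rho(v)\le\beta(\lambda)$.
As $C\subseteq F_v$, we can define $c$ on $C$ by restricting the given ranking of $D[F_v]$.
In this way, every vertex $y$ with a label $\lambda$ satisfies $c(y)\le\beta(\lambda)\le k$.
Together with (T3), this shows that all values are at most $k+p$ and at most $p$ vertices have a value greater than~$k$.

It remains to show that every strong set $Z$ has a unique vertex of largest value.
If $Z$ avoids $S$, then it lies in a strong component of $D\setminus S$, on which $c$ is a ranking.
Otherwise, choose $x\in Z\cap S$ with $c(x)$ largest, and let $\sigma$ be its slot.
Every $y\in Z\setminus\{x\}$ satisfies one of the following:
\[
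I(y)\cap J_\sigma=\emptyset,\qquad\text{or}\qquad I(y)\subseteq J_\sigma\text{ and }c(y)<c(x).
\]
This follows from (T1) if $y$ has a slot, and from (T2) if $y$ has a label.
Let $Z^-$ and $Z^+$ be the sets of vertices $y\in Z$ such that $I(y)$ lies entirely to the left and entirely to the right of $J_\sigma$, respectively.
By~\eqref{eq:arc}, there is no arc from $Z\setminus Z^-$ to $Z^-$, and none from $Z^+$ to $Z\setminus Z^+$.
Since $Z$ is strong and $x$ is in neither set, both sets are empty.
Hence $c(y)<c(x)$ for all $y\in Z\setminus\{x\}$.
\end{proof}

Next, we use Theorem~\ref{thm:closure} to show that small templates are enough.

\begin{lemma}\label{lem:complete}
Assume that $k+p\le d$ and that $D$ has a $(k,p)$-ranking.
Then, for some $m\le(p+1)\cdot4^{d+1}$, there is a $(k,p)$-template with $m$ slots and $2m+1$ labels whose instance has a placement.
\end{lemma}

\begin{proof}
Let $c$ be a $(k,p)$-ranking and $X$ be the set of vertices of value greater than~$k$.
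By Observation~\ref{obs:ranking}(i), $D$ has an elimination forest $T$ of height at most $k+p\le d$ in which $c$ strictly decreases from parents to children.
Theorem~\ref{thm:closure}, applied with $W=X\cup\{r\}$, gives a set $S\supseteq X\cup\{r\}$ of size $m\le(p+1)\cdot4^{d+1}$ that is $F$-closed and $T$-closed.

First, we write $T$ as a word with a pair of brackets for each vertex of~$S$.
Let $U=V(D)$, or $U=T_x\setminus\{x\}$ for some $x\in S$.
To define the word $w(U)$, list the strong components of $D[U]$ in a topological order.
Each of them is $T_y$ for a root $y$ in the first case, and for a child $y$ of $x$ in the second.
If $y\notin S$, keep $T_y$ as a single letter.
If $y\in S$, replace it by
\[
\langle_y\ \ w(T_y\setminus\{y\})\ \ \rangle_y .
\]
Since $S$ is $T$-closed, $w(V(D))$ has one pair of brackets for each vertex of $S$, and by Observation~\ref{obs:top}(ii) its other letters are the strong components of $D\setminus S$.
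The $2m$ brackets cut this word into $L=2m+1$ possibly empty stretches, which we number from left to right.
For $x\in S$, let $J_x$ be the set of numbers of the stretches between $\langle_x$ and $\rangle_x$.
For example, in
\[
C_1\ \langle_x\ C_2\ \langle_y\ C_3\ \rangle_y\ C_4\ C_5\ \rangle_x
\]
we have $L=5$, $J_x=[2,4]$, and $J_y=\{3\}$, and both $C_4$ and $C_5$ lie in stretch~$4$.

Now we define the template.
Its slots are indexed by $S$, and the slot $x$ has interval $J_x$ and rank $c(x)$.
The budgets are
\[
\beta(\lambda)=\min\bigl(\{k\}\cup\{c(x)-1\mid x\in S,\ \lambda\in J_x\}\bigr).
\]
For distinct $x,y\in S$, the intervals $J_x$ and $J_y$ are disjoint unless one of the two vertices, say $x$, is an ancestor of the other in~$T$.
In that case, $J_y\subseteq J_x$ and $c(y)<c(x)$.
This gives~(T1).
Condition (T2) holds by the definition of $\beta$, and (T3) holds as $|X|\le p$.

We give every $x\in S$ its own slot.
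Every other vertex receives as its label the number of the stretch that contains its strong component of $D\setminus S$.
To check the lists, let $C$ be such a component, $\lambda$ be its label, and $v\in C$.
The set $C$ avoids $X$, so $c$ is at most $k$ on~$C$.
If $x\in S$ and $\lambda\in J_x$, then $C\subseteq T_x\setminus\{x\}$, so $c$ is at most $c(x)-1$ on~$C$.
Hence $\rk(D[C])\le\beta(\lambda)$ by Observation~\ref{obs:ranking}(ii).
Since $S$ is also $F$-closed, $C=F_u$ for some vertex $u$, and so $F_v\subseteq C$.
As $r\in S$, we have $v\ne r$, and
\[
\rho(v)=\rk(D[F_v])\le\rk(D[C])\le\beta(\lambda).
\]
Thus $\lambda\in\Lambda(v)$.

Finally, we check~\eqref{eq:arc} for an arc $(u,v)$ of~$D$.
If $u$ and $v$ lie in the same strong component of $D\setminus S$, then $I(u)=I(v)$.
If one of them belongs to $S$ and is an ancestor of the other in $T$, then one of $I(u)$ and $I(v)$ contains the other.
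In both cases, \eqref{eq:arc} holds.
In the remaining case, either $u$ and $v$ lie in different trees of $T$, or their lowest common ancestor $x$ belongs to $S$ and differs from both.
Let $U=V(D)$ or $U=T_x\setminus\{x\}$, accordingly.
Then $u$ and $v$ lie in different strong components of $D[U]$, and the component of $u$ is listed first because of the arc $(u,v)$.
So $\max I(u)\le\min I(v)$, which implies~\eqref{eq:arc}.
\end{proof}

\begin{lemma}\label{lem:improve}
Let $k+p\le d$.
Given $D$, $F$, $r$, and an optimal ranking of $D[F_v]$ for every $v\ne r$, we can find a $(k,p)$-ranking of $D$, or correctly report that there is none, in time $2^{2^{\Ocal(d)}}\cdot n^{\Ocal(1)}$, where $n=|V(D)|$.
\end{lemma}

\begin{proof}
The given rankings determine $\rho$.
For every positive integer $m\le(p+1)\cdot4^{d+1}$, we enumerate the $(k,p)$-templates with $m$ slots and $L=2m+1$ labels, and we apply Theorem~\ref{thm:placement} to their instances.
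If some instance has a placement, Lemma~\ref{lem:sound} gives a $(k,p)$-ranking.
If none has, then there is no $(k,p)$-ranking by Lemma~\ref{lem:complete}.
For each $m$, there are at most $(k+2)^L\cdot\bigl(L^2(d+1)\bigr)^m$ templates.
As $m+L=2^{\Ocal(d)}$, the total number of templates is $2^{2^{\Ocal(d)}}$, and each instance is solved in time $2^{2^{\Ocal(d)}}\cdot n^{\Ocal(1)}$.
\end{proof}

\subsection{The algorithm}

We first remove the assumption that optimal rankings of the subtrees are given, and then the assumption that $F$ is given.

\begin{lemma}\label{lem:compress}
Let $k+p\le d$.
Given a non-empty digraph $D$ on $n$ vertices and an elimination forest $F$ of $D$ of height at most $d$, we can find a $(k,p)$-ranking of $D$, or correctly report that there is none, in time $2^{2^{\Ocal(d)}}\cdot n^{\Ocal(1)}$.
\end{lemma}

\begin{proof}
We compute an optimal ranking of $D[F_x]$ for every vertex $x$, treating children before their parents.
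When we reach $x$, the restriction of $F$ to $F_x$ is an elimination forest of $D[F_x]$ with root $x$ and height at most~$d$.
Optimal rankings are known for the subtrees of all its other vertices.
So we can use Lemma~\ref{lem:improve} to look for a $(k',0)$-ranking of $D[F_x]$ for $k'=0,1,\dots,d$ in turn.
One of these searches succeeds, as $\rk(D[F_x])\le d$, and the first ranking found is optimal.
Once all vertices are treated, we apply Lemma~\ref{lem:improve} to $D$, $F$, any root of $F$, and $(k,p)$.
In total, we apply that lemma at most $n(d+1)+1$ times.
\end{proof}

The following is the full version of Theorem~\ref{thm:deletion-simple}.

\begin{theorem}\label{thm:deletion}
Let $D$ be a digraph on $n$ vertices and $k,p$ be non-negative integers.
There is a deterministic algorithm with run time $2^{2^{\Ocal(k+p)}}\cdot n^{\Ocal(1)}$ that outputs a set $X$ of at most $p$ vertices and an elimination forest of $D\setminus X$ of height at most $k$, or correctly reports that $\rk(D\setminus X)>k$ for every set $X$ of at most $p$ vertices.
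\end{theorem}

\begin{proof}
Let $d=k+p+1$ and $V(D)=\{v_1,\dots,v_n\}$.
For $i=0,\dots,n$, we compute a $(k,p)$-ranking of $D_i=D[\{v_1,\dots,v_i\}]$, starting with the empty ranking of $D_0$.
Given such a ranking of $D_{i-1}$, we extend it to a ranking of $D_i$ by giving $v_i$ the value~$d$.
Observation~\ref{obs:ranking}(i) turns this into an elimination forest of $D_i$ of height at most $d$, to which we apply Lemma~\ref{lem:compress}.
If $D_i$ has no $(k,p)$-ranking, then neither has $D$, and by Observation~\ref{obs:ranking}(iii) we can give the negative answer.
Otherwise, we continue with the ranking found.

At the end, we have a $(k,p)$-ranking of~$D$.
We output the set $X$ of vertices of value greater than $k$, together with the forest that Observation~\ref{obs:ranking}(i) gives for the restriction of the ranking to $D\setminus X$.
The algorithm applies Lemma~\ref{lem:compress} at most $n$ times, which gives the run time.
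\end{proof}

Theorem~\ref{thm:main} is the case $p=0$ of Theorem~\ref{thm:deletion}.

\subsection{Star height}\label{sec:star}

The \emph{star height} of a regular language is the least nesting depth of Kleene stars in a regular expression for it.
Consider the minimal deterministic automaton of a non-empty regular language, with its dead state removed.
The language is \emph{bideterministic} if this automaton has a single accepting state and no state is entered by two transitions with the same letter.
The \emph{transition digraph} of the automaton has an arc $(u,v)$ whenever some transition leads from $u$ to~$v$.
It may have loops, which count as cycles in Definition~\ref{def:cr}.

\begin{proposition}[McNaughton~\cite{McNaughton}, see also~\cite{Gruber}]\label{prop:mcnaughton}
The star height of a bideterministic language equals the cycle rank of the transition digraph of its minimal deterministic automaton without the dead state.
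\end{proposition}

\begin{proof}[Proof of Corollary~\ref{cor:star}]
We minimize the automaton in polynomial time, remove the dead state, and take the transition digraph~$D$.
By Proposition~\ref{prop:mcnaughton} and Theorem~\ref{thm:main}, it suffices to construct a loopless digraph with the same cycle rank.
A single vertex with a loop has cycle rank one.
So, as in Observation~\ref{obs:ranking}, $\rk(D)\le k$ holds if and only if $D$ has a ranking with values at most $k$ that is positive on all vertices with a loop.
Obtain $D'$ by replacing the loop at each such vertex $v$ by a new vertex $v'$ and the arcs $(v,v')$ and $(v',v)$.

A ranking of $D$ as above extends to $D'$ by giving all new vertices the value zero.
Indeed, a strong set of $D'$ with at least two vertices meets $V(D)$ in a strong set, and if it contains $v'$, then it contains~$v$.
Conversely, given a ranking $c$ of $D'$, replace $c(v)$ by $\max\{c(v),c(v')\}$ for every $v$ with a loop.
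This value is positive, since $\{v,v'\}$ is strong.
For a strong set $Z$ of $D$, adding the new vertices attached to $Z$ gives a strong set of $D'$, in which $c$ has a unique maximum.
Hence the modified values have a unique maximum in~$Z$.
We conclude that $\rk(D')=\rk(D)$.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{Bodlaender96}
H.~L. Bodlaender.
A linear-time algorithm for finding tree-decompositions of small treewidth.
\emph{SIAM J. Comput.} 25(6), 1996.

\bibitem{Rankings}
H.~L. Bodlaender, J.~S. Deogun, K.~Jansen, T.~Kloks, D.~Kratsch, H.~M\"uller, and Z.~Tuza.
Rankings of graphs.
\emph{SIAM J. Discrete Math.} 11(1), 1998.

\bibitem{BK96}
H.~L. Bodlaender and T.~Kloks.
Efficient and constructive algorithms for the pathwidth and treewidth of graphs.
\emph{J. Algorithms} 21(2), 1996.

\bibitem{CLMS}
V.~Campos, R.~Lopes, A.~K. Maia, and I.~Sau.
Adapting the directed grid theorem into an FPT algorithm.
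\emph{SIAM J. Discrete Math.} 36(3), 2022.

\bibitem{CLLOR}
J.~Chen, Y.~Liu, S.~Lu, B.~O'Sullivan, and I.~Razgon.
A fixed-parameter algorithm for the directed feedback vertex set problem.
\emph{J. ACM} 55(5), 2008.

\bibitem{CEM}
R.~Chitnis, L.~Egri, and D.~Marx.
List $H$-coloring a graph by removing few vertices.
\emph{Algorithmica} 78(1), 2017.

\bibitem{Cygan}
M.~Cygan, F.~V. Fomin, \L.~Kowalik, D.~Lokshtanov, D.~Marx, M.~Pilipczuk, M.~Pilipczuk, and S.~Saurabh.
\emph{Parameterized Algorithms}.
Springer, 2015.

\bibitem{Eggan}
L.~C. Eggan.
Transition graphs and the star-height of regular events.
\emph{Michigan Math. J.} 10(4), 1963.

\bibitem{EL}
S.~C. Eisenstat and J.~W.~H. Liu.
The theory of elimination trees for sparse unsymmetric matrices.
\emph{SIAM J. Matrix Anal. Appl.} 26(3), 2005.

\bibitem{FP}
F.~V. Fomin and M.~Pilipczuk.
On width measures and topological problems on semi-complete digraphs.
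\emph{J. Combin. Theory Ser. B} 138, 2019.

\bibitem{GHT}
A.~C. Giannopoulou, P.~Hunter, and D.~M. Thilikos.
LIFO-search: a min--max theorem and a searching game for cycle-rank and tree-depth.
\emph{Discrete Appl. Math.} 160(15), 2012.

\bibitem{GLM}
G.~C.~M. Gomes, R.~Lopes, and M.~Mnich.
Revisiting the directed pathwidth of $h$-semicomplete digraphs.
arXiv preprint, October 2026.

\bibitem{Gruber}
H.~Gruber.
Digraph complexity measures and applications in formal language theory.
\emph{Discrete Math. Theor. Comput. Sci.} 14(2), 2012.

\bibitem{HKLW}
M.~Hatzel, O.~Kwon, M.~Lee, and S.~Wiederrecht.
Unavoidable butterfly minors in digraphs of large cycle rank.
arXiv:2507.11814, 2025.

\bibitem{JRST}
T.~Johnson, N.~Robertson, P.~D. Seymour, and R.~Thomas.
Directed tree-width.
\emph{J. Combin. Theory Ser. B} 82(1), 2001.

\bibitem{KU}
E.~Kayaaslan and B.~U\c{c}ar.
Reducing elimination tree height for parallel LU factorization of sparse unsymmetric matrices.
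In \emph{Proc. HiPC}, 2014.

\bibitem{KKPW}
E.~J. Kim, S.~Kratsch, M.~Pilipczuk, and M.~Wahlstr\"om.
Flow-augmentation I: directed graphs.
\emph{J. ACM} 72(1), 2025.
Preliminary version in \emph{Proc. STOC}, 2022.

\bibitem{KKL}
S.~Kim, O.~Kwon, and M.~Lee.
An FPT algorithm for cycle rank on semi-complete digraphs.
arXiv:2606.29336, 2026.

\bibitem{KKT}
K.~Kitsunai, Y.~Kobayashi, and H.~Tamaki.
On the pathwidth of almost semicomplete digraphs.
In \emph{Proc. ESA}, 2015.

\bibitem{McNaughton}
R.~McNaughton.
The loop complexity of pure-group events.
\emph{Information and Control} 11, 1967.

\bibitem{OPW}
G.~Osipov, M.~Pilipczuk, and M.~Wahlstr\"om.
Parameterized complexity of MinCSP over the point algebra.
In \emph{Proc. ESA}, 2024.

\bibitem{RSV}
B.~Reed, K.~Smith, and A.~Vetta.
Finding odd cycle transversals.
\emph{Oper. Res. Lett.} 32(4), 2004.

\bibitem{RRSS}
F.~Reidl, P.~Rossmanith, F.~S\'anchez Villaamil, and S.~Sikdar.
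A faster parameterized algorithm for treedepth.
In \emph{Proc. ICALP}, 2014.

\bibitem{Tamaki}
H.~Tamaki.
A polynomial time algorithm for bounded directed pathwidth.
In \emph{Proc. WG}, 2011.

\end{thebibliography}

\end{document}
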